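\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}\newcommand{\cM}{\mathcal M}\newcommand{\cK}{\mathcal K}
\newcommand{\fS}{\mathfrak S}\newcommand{\one}{\mathbf 1}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\Mat}{\mathrm M}\newcommand{\tr}{\operatorname{tr}}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\title[Spherical recurrence in dimensions three and four]{Spherical recurrence and locally isometric embeddings of trees in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Work of Magyar, Bulinski and Lyall--Magyar shows that a positive density subset of $\Z^d$, $d\ge5$, contains every tree whose squared edge lengths are large members of a suitable arithmetic progression. We prove this for all $d\ge3$, which is the full possible range. In dimension three the result appears to be new even for a single edge. We also show that the progression can be chosen independently of the size of the tree exactly when $d\ge4$. This completes the answer to a question of Bulinski. In dimension three we replace the circle method by $3$-adic measure rigidity and a sieve, and we use the recent exclusion of Landau--Siegel zeros.
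\end{abstract}
\maketitle

\section{Introduction}

\subsection{Combinatorial results}

Write $d^*(B)$ for the upper Banach density of $B\subset\Z^d$. Our starting point is the following theorem.

\begin{thm}[Magyar \cite{M1}]\label{magyar}
If $d\ge5$ and $B\subset\Z^d$ has $d^*(B)>\epsilon$, then for some $q$, bounded in terms of $\epsilon$ and $d$, every large multiple of $q^2$ is a squared distance between two points of $B$.
\end{thm}

Bulinski \cite{Bu} generalised this from single edges to trees with $m$ vertices, with $q$ depending on $m$, and asked whether that dependence is needed. Lyall and Magyar \cite[Theorem 3]{LM} removed it. All of these results assume $d\ge5$. For $d\le2$ they fail, because the sums of two squares have density zero. We settle the two remaining dimensions. Here is the simplest case.

\begin{prop}[Distances in $\Z^3$]
If $B\subset\Z^3$ has $d^*(B)>\epsilon$, then for some $q\le Q(\epsilon)$ every number $q^2n$, with $n$ large and $n\not\equiv0,4,7\pmod 8$, is a squared distance between two points of $B$.
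\end{prop}

For the general statement we use the terminology of \cite{Bu}. Define the following sets of positive integers:
\[
\cA_3=\{n: n\not\equiv0,4,7 \bmod 8\},\qquad \cA_4=\{n:4\nmid n\},\qquad \cA_d=\Z_{>0}\quad(d\ge5).
\]

\begin{mydef}
An \emph{edge-labelled tree} is a finite tree $(V,E)$ with a map $\phi:E\to\Z_{>0}$. A \emph{locally isometric embedding} of it is an injection $\iota:V\to\Z^d$ with $|\iota(u)-\iota(v)|^2=\phi(\{u,v\})$ for each edge $\{u,v\}$. We say that $B$ \emph{contains all large $(q,m)$-trees} if, for some $N_0$, every tree with $m$ vertices and labels in $\{q^2n:n\in\cA_d,\ n>N_0\}$ has such an embedding with image in $B$.
\end{mydef}

\begin{thm}\label{main}
Let $d\ge3$ and $0<\epsilon<1$, and let $B\subset\Z^d$ have $d^*(B)>\epsilon$.
\begin{enumerate}
\item[(i)] If $d=3$, then for each $m$ there is $q\le Q(\epsilon,m)$ such that $B$ contains all large $(q,m)$-trees.
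\item[(ii)] If $d\ge4$, then there is a single $q\le Q(\epsilon,d)$ such that $B$ contains all large $(q,m)$-trees for every $m$. Each tree can be placed within one coset of $q\Z^d$.
\end{enumerate}
\end{thm}

Our proof of (ii) treats all $d\ge4$ together, but its new content is the case $d=4$. The next result explains the form of Theorem~\ref{main}. Its first part shows that Bulinski's question has a negative answer in dimension three.

\begin{thm}\label{sharp}
\begin{enumerate}
\item[(i)] For each $\delta>0$ there is $B\subset\Z^3$ with $d^*(B)>1-\delta$ and the following property. For every infinite arithmetic progression there is an $m$ such that no star labelled by $m$ consecutive terms of the progression has a locally isometric embedding into $B$.
\item[(ii)] For $d=3,4$ there is a set of density $5^{-d}$ which, for every $q$, misses the squared distance $4^aq^2$ for infinitely many $a$.
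\item[(iii)] For $d=3,4$ and each $q$ there is a set of density $4^{-d}$ with no squared distance $q^2n$, $n$ odd.
\end{enumerate}
\end{thm}

Thus the power of $4$ dividing $n$ has to be restricted. Also, $q$ has to depend on $B$, although its size need not. An obstruction similar to (iii), for dilated spheres in dimension $d\ge5$, appears in \cite{GP}.

In dimension three our method gives no explicit bound for $Q$, and it does not place the tree in a coset of $q\Z^3$. We also leave the following open.

\begin{question}
Can $q$ be taken independent of $m$ in Theorem~\ref{main}(i) if only paths are considered?
\end{question}

\subsection{Ergodic results}

Furstenberg's correspondence principle (see \cite[\S1.2]{Bu}) associates to $B\subset\Z^d$ an ergodic action $T:\Z^d\curvearrowright(X,\mu)$ and a set $\widetilde B\subset X$ of measure $d^*(B)$. If $F\subset\Z^d$ is finite and $\mu(\bigcap_{v\in F}T^{-v}\widetilde B)>0$, then $B$ contains a translate of $F$. Theorem~\ref{main} therefore follows from this recurrence statement.

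\begin{thm}\label{rec}
Let $d\ge3$, let $T:\Z^d\curvearrowright(X,\mu)$ be ergodic and let $\mu(B)>\epsilon$. For each $m$ there are $q$ and $N_0$ such that every tree with $m$ vertices and labels in $\{q^2n:n\in\cA_d,\ n>N_0\}$ has a locally isometric embedding $\iota$ with
\[
\mu\Big(\bigcap_{v\in V}T^{-\iota(v)}B\Big)>0 .
\]
If $d=3$, then $q\le Q(\epsilon,m)$. If $d\ge4$, then $q\le Q(\epsilon,d)$ does not depend on $m$, and $\iota(V)\subset q\Z^d$.
\end{thm}

Let $S_n=\{v\in\Z^d:|v|^2=n\}$ and $e(t)=e^{2\pi it}$, and put $\widehat\nu(\theta)=\sum_v\nu(v)e(\theta\cdot v)$. All limits in $n$ are taken along $\cA_d$. The main new ingredient is a three-dimensional substitute for the exponential sum estimate behind Theorem~\ref{magyar}.

\begin{thm}\label{exp3}
Let $d=3$ and $\eta>0$. There are positive integers $k,M$ and probability measures $\nu_n$ on $S_{k^2n}$, for $n\in\cA_3$, such that $\max_v\nu_n(v)\to0$ and
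\[
\limsup_{n\to\infty}|\widehat{\nu_n}(\theta)|\le\eta\qquad\text{for every }\theta\in\R^3\setminus M^{-1}\Z^3 .
\]
\end{thm}

The measure $\nu_n$ is the law of $gv$, where $v\in S_n$ is a random primitive point and $g$ is a random integral similarity of ratio $k$. Measure rigidity gives cancellation in the average over $g$, unless the products $\theta_iv_j$ are close to rationals with small denominators. A sieve shows that few $v$ behave in this way.

Several of the ideas have precedents. Ratner's theorem was applied to Hecke points by Eskin and Oh \cite{EO}, and to expanding curves in torus bundles by Elkies and McMullen \cite{EM}. We use the linearisation method of Dani and Margulis \cite{DM}, and Proposition~\ref{weyl} is analogous to the theorem of \cite{BFLM} on random walks on tori. Khayutin \cite{Kh} combined measure rigidity with a sieve in the absence of Siegel zeros. The measure increment and the removal of leaves come from \cite{Bu}.

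\section{Main tools from number theory and homogeneous dynamics}

We quote three results. The first is a recent preprint of OpenAI \cite{OA}. Further proofs have been written by Banks \cite{Ba} and Kerr \cite{Ke}.

\begin{thm}[No Landau--Siegel zeros]\label{siegel}
There is an absolute $c>0$ such that $(1-\beta)\log q\ge c$ for every real zero $\beta\in(0,1)$ of the $L$-function of every primitive real character of conductor $q\ge3$.
\end{thm}

It is needed only for $d=3$, and only through the following consequence. Let $S_n^*$ be the set of primitive vectors in $S_n\subset\Z^3$.

\begin{lemma}\label{count}
For $n\in\cA_3$ we have $|S_n^*|\gg\sqrt n\prod_{2<p\le n}\big(1+(\tfrac{-n}{p})p^{-1}\big)$.
\end{lemma}

\begin{proof}
Let $\chi=(\frac{-4n}{\cdot})$. Gauss's formula for $|S_n^*|$ and Dirichlet's class number formula give $|S_n^*|\asymp\sqrt n\,L(1,\chi)$. Theorem~\ref{siegel} and \cite[Theorem 11.4]{MV} give $(L'/L)(\sigma,\chi)\ll\log 4n$ for $1\le\sigma\le2$. Hence $L(1,\chi)\asymp L(1+1/\log 4n,\chi)\asymp\prod_{p\le n}(1+\chi(p)/p)$.
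\end{proof}

The second is the measure classification of Ratner \cite{Ra} and Margulis--Tomanov \cite{MT}, in the arithmetic form of \cite[Theorem 2]{To}.

\begin{thm}[Measure rigidity]\label{ratner}
Let $\mathbf G$ be a connected linear algebraic $\Q$-group such that $\Gamma=\mathbf G(\Z[1/3])$ is a lattice in $G=\mathbf G(\R)\times\mathbf G(\Q_3)$. Let $U<\mathbf G(\Q_3)$ be a one-parameter unipotent subgroup. Every ergodic $U$-invariant probability measure on $\Gamma\backslash G$ is the $g^{-1}Lg$-invariant measure on a closed orbit $\Gamma Lg$. Here $L$ has finite index in $\mathbf P(\R)\times\mathbf P(\Q_3)$ for a connected $\Q$-subgroup $\mathbf P<\mathbf G$, and $gUg^{-1}\subset L$.
\end{thm}

The third is Kloosterman's refinement of the circle method, in the form given by Magyar \cite{M2} (see also \cite{Hu}). For $b\in\Q/\Z$ and $\xi\in\Q^d$, let $\mathcal G(b,\xi)$ be the mean of the periodic function $e(b|x|^2+\xi\cdot x)$ on $\Z^d$. Put
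\[
K_n(k,\xi)=\sum_{b\text{ of order }k}e(-bn)\,\mathcal G(b,\xi).
\]
For $b$ of order $k$, the Gauss sum vanishes unless $k\xi\in\Z^d$. It satisfies $|\mathcal G(b,\xi)|\le 2^{d/2}k^{-d/2}$, and the factor $2^{d/2}$ may be omitted when $k$ is odd.

\begin{thm}\label{kloos}
Let $d\ge4$. Uniformly in $\theta\in\R^d$,
\[
n^{1-d/2}\sum_{v\in S_n}e(\theta\cdot v)=c_d\sum_{k\le\sqrt n}\ \sum_{\xi\in k^{-1}\Z^d}K_n(k,\xi)\,\psi(k(\theta-\xi))\,\widetilde\sigma(\sqrt n(\theta-\xi))+O(n^{-1/5}).
\]
Here $\psi$ is a bump function supported in $[-\frac14,\frac14]^d$ and equal to $1$ near $0$, and $\widetilde\sigma$ is the Fourier transform of the normalised measure on the unit sphere. Moreover $|K_n(k,\xi)|\ll k^{-4/3}(2^r\gcd(n,k'))^{1/2}$ when $k=2^rk'$ with $k'$ odd.
\end{thm}

Summing the last bound gives
\begin{equation}\label{tail}
\sum_{k>Z}\max_\xi|K_n(k,\xi)|\ll n^{o(1)}Z^{-1/3}\qquad(Z\ge1/2).
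\end{equation}

\section{Exponential sums in dimension three}

Write $\|t\|$ for the distance from $t$ to $\Z$. Theorem~\ref{exp3} rests on two propositions.

\begin{prop}[A Weyl inequality for similarities]\label{weyl}
There are probability measures $\pi_\ell$ on $\{g\in\Mat_3(\Z):g^{\mathsf T}g=9^\ell I\}$, for $\ell\ge1$, with the following property. For each $\eta>0$ there is an integer $R$ such that, if $\ell\ge R$ and $Z\in\Mat_3(\R)$ satisfy
\[
\Big|\int e(\tr gZ)\,d\pi_\ell(g)\Big|\ge\eta ,
\]
then $\max_{i,j}\|NZ_{ij}\|\le R\,3^{-\ell}$ for some integer $1\le N\le R$.
\end{prop}

\begin{prop}[Non-concentration]\label{nc}
There is an absolute constant $C_0$ with the following property. For each $0<\delta<1/4$ there is an integer $R'$ such that, if $\alpha\in\R$ is not a rational with denominator at most $R'$, then
\[
\limsup_{n\to\infty}\frac{|\{(x,y,z)\in S_n^*:\|\alpha z\|\le\delta\}|}{|S_n^*|}\le C_0\delta^{1/4}.
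\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{exp3}]
Take $R$ from Proposition~\ref{weyl} applied with $\eta/2$. Choose $\delta<1/4$ with $RC_0\delta^{1/4}\le\eta/2$, and take $R'$ from Proposition~\ref{nc}. Choose $\ell\ge R$ with $R3^{-\ell}\le\delta$, and put $k=3^\ell$ and $M=(RR')!$. Let $\nu_n$ be the law of $gv$, where $g\sim\pi_\ell$ and $v$ is independent and uniform in $S_n^*$. Then $\max_v\nu_n(v)\le|S_n^*|^{-1}\to0$.

Suppose that $\theta_i\notin M^{-1}\Z$. Then Proposition~\ref{nc} applies to each $N\theta_i$ with $N\le R$. So all but a proportion $\eta/2+o(1)$ of the points $v=(x,y,z)\in S_n^*$ have $\|N\theta_iz\|>\delta$ for every $N\le R$. The matrix $Z=v\theta^{\mathsf T}$ has $\theta_iz$ as an entry, and $\tr gZ=\theta\cdot gv$. For these $v$, the average of $e(\theta\cdot gv)$ over $g$ therefore has modulus less than $\eta/2$.
\end{proof}

\subsection{Proof of Proposition~\ref{weyl}}

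\emph{Step 1: the measures.} In a suitable basis of $\Z_3^3$, the sum of three squares becomes $x_+x_--x_0^2$. Put $k=3^\ell$ and define elements of $\SO_3(\Q_3)$ by
\[
u(s)x=(x_++2sx_0+s^2x_-,\ x_0+sx_-,\ x_-),\qquad a_\ell x=(kx_+,\ x_0,\ k^{-1}x_-).
\]
Then $a_\ell u(t)=u(kt)a_\ell$. Let $U=u(\Q_3)$.

For each $h\in\SO_3(\Q_3)$, the lattice $\Z[1/3]^3\cap h\Z_3^3$ is positive definite and unimodular of rank three, so it is isometric to $\Z^3$. Hence $\gamma h\in\SO_3(\Z_3)$ for some $\gamma\in\SO_3(\Z[1/3])$, which is unique up to left multiplication by $\SO_3(\Z)$. For $s\in\Z_3$, let $\gamma_s$ be such an element for $h=u(s)a_\ell$. The matrix $kh^{-1}$ is $3$-integral, so $k\gamma_s\in\Mat_3(\Z)$. Define $\pi_\ell$ to be the law of $k\sigma\gamma_s$, for independent uniform $\sigma\in\SO_3(\Z)$ and $s\in\Z_3$.

\emph{Step 2: a homogeneous space.} Let $\mathbf G=\Mat_3\rtimes\SO_3$, with product $(m,h)(m',h')=(m+hm',hh')$, and let $G,\Gamma$ be as in Theorem~\ref{ratner}. By Step 1, each point of $\mathcal X=\Gamma\backslash G$ has a representative $(m,h)$ with $h\in\SO_3(\R)\times\SO_3(\Z_3)$, and $\mathcal X$ is compact. Let $\chi$ be the character of $\R\times\Q_3$ that is trivial on $\Z[1/3]$ and has $\chi(t,0)=e(t)$. On these representatives, the formula
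\[
\Psi(\Gamma(m,h))=\frac1{24}\sum_{\sigma\in\SO_3(\Z)}\chi(\tr\sigma m)
\]
defines a continuous function on $\mathcal X$.

Let $x_Z=\Gamma(m,1)$, where $m$ has real component $kZ$ and $3$-adic component $0$. Let $\mu_{\ell,Z}$ be the law of $x_Zu(s)a_\ell$ for uniform $s\in\Z_3$. Multiplying on the left by $(0,\gamma_s)\in\Gamma$ shows that
\[
\int\Psi\,d\mu_{\ell,Z}=\int e(\tr gZ)\,d\pi_\ell(g).
\]
Also, $\mu_{\ell,Z}$ is invariant under $u(t)$ whenever $|t|_3\le k$.

Suppose the proposition fails for $\eta$, and take a counterexample $(\ell_j,Z_j)$ for each $R=j$. A subsequence of $\mu_j=\mu_{\ell_j,Z_j}$ converges weakly to a $U$-invariant probability measure $\mu$ with $|\int\Psi\,d\mu|\ge\eta$.

\emph{Step 3: the ergodic components.} For $x=\Gamma(m,h)$ and $N\ge1$, the set
\[
\Lambda_N(x)=\{h^{-1}(r-m):r\in N^{-1}\Mat_3(\Z[1/3])\}\subset\Mat_3(\R)\times\Mat_3(\Q_3)
\]
does not depend on the representative. For $\zeta\in\Mat_3(\Q_3)$, let $\zeta_+,\zeta_0,\zeta_-\in\Q_3^3$ list the respective coordinates of its three columns. We give $\Q_3^3$ the maximum norm. Let $Y(N,C,\kappa)$ be the set of $x$ for which $\Lambda_N(x)$ contains a pair $(\xi,\zeta)$ such that
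\[
\text{every column of $\xi$ has length}<C,\qquad|\zeta_+|_3\le C,\qquad|\zeta_0|_3,|\zeta_-|_3\le\kappa .
\]
This set is open when $\kappa>0$. We claim that each $U$-ergodic probability measure $\nu$ either has $\int\Psi\,d\nu=0$ or is carried by $\bigcup_{N,C\in\Z_{>0}}Y(N,C,0)$.

Take $\mathbf P,L,g$ from Theorem~\ref{ratner}. Every proper connected $\Q$-subgroup of $\SO_3$ is a torus, and the projection of $\mathbf P$ contains a nontrivial unipotent element. So $\mathbf P$ projects onto $\SO_3$. Consequently $\mathbf W=\mathbf P\cap\Mat_3$ is a subspace stable under left multiplication by $\SO_3$. It is thus a left ideal of $\Mat_3$, and it is normal in $\mathbf G$.

Suppose that $\mathbf W\ne0$. The trace is not identically zero on $\mathbf W(\R)$, which contains $w^{\mathsf T}w$ along with $w$. The divisible group $\mathbf W(\R)$ lies in $L$, so $\nu$ is invariant under right translation by it. Translation by $w$ multiplies the $\sigma$-term of $\Psi$ by $e(\tr\sigma h_\infty w)$, where $h_\infty$ is the real component of $h$. This is a nontrivial character of $w$. Averaging over growing balls in $\mathbf W(\R)$ gives $\int\Psi\,d\nu=0$.

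Suppose that $\mathbf W=0$. By the conjugacy of Levi subgroups, $\mathbf P$ fixes some $r\in\Mat_3(\Q)$ under the affine action $(m,h)\cdot r=m+hr$. Each $y=(m,h)\in Lg$ has $yUy^{-1}\subset\mathbf P(\Q_3)$. So $U$ fixes the $3$-adic component $\zeta$ of $y^{-1}\cdot r=h^{-1}(r-m)$, which means that $\zeta_0=\zeta_-=0$. The claim follows.

By the ergodic decomposition, there are $N,C$ and $0<c<1$ with $\mu(Y(N,C,0))>c$.

\emph{Step 4: linearisation.} Put $\lambda=(9/c)^2$, and fix $0<\kappa\le C$ with $4N^2C^3\lambda^2\kappa<1$. For large $j$ we have $\mu_j(Y(N,C,\kappa))>c$. Fix such a $j$ and write $\ell=\ell_j$, $Z=Z_j$.

Let $\mathcal R$ be the set of $r\in N^{-1}\Mat_3(\Z[1/3])$ such that the columns of $r-kZ$ have length less than $C$. For $r\in\mathcal R$ and $s\in\Z_3$, put $\zeta=a_\ell^{-1}u(-s)r$ and
\[
\varphi_r(s)=\max\big(|\zeta_+|_3/C,\ |\zeta_0|_3/\kappa,\ |\zeta_-|_3/\kappa\big).
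\]
Then the sets $\{\varphi_r\le1\}$, $r\in\mathcal R$, cover a subset of $\Z_3$ of measure greater than $c$.

The larger sets $\{\varphi_r\le\lambda\}$ are pairwise disjoint. Indeed, suppose that those of $r$ and $r'$ meet, and let $w$ be a column of $r-r'$. The number $t=N^2|w|^2\in\Z[1/3]$ is less than $4N^2C^2$. Evaluating $x_+x_--x_0^2$ on $a_\ell^{-1}u(-s)w$, at a common point $s$, gives $|t|_3\le\lambda^2C\kappa$. Thus $|t|\,|t|_3<1$. This forces $t=0$, and so $w=0$.

Next suppose that $\varphi_r\le1$ on a proportion $t>0$ of a ball $J'\subset\Z_3$ of measure $|J'|$. That subset contains three points at mutual distances at least $t|J'|/3$. The entries of $\zeta$ are polynomials of degree at most two in $s$, so Lagrange interpolation gives $\varphi_r\le9t^{-2}$ throughout $J'$.

Assume now that every $\varphi_r$ exceeds $\lambda$ somewhere on $\Z_3$. Split $\{\varphi_r\le\lambda\}$ into maximal balls $J$, and apply the previous paragraph to the ball $J'\supset J$ of measure $3|J|$. We get $|J\cap\{\varphi_r\le1\}|\le9\lambda^{-1/2}|J|=c|J|$. Summing over $J$ and $r$, and using disjointness, we find that the sets $\{\varphi_r\le1\}$ have total measure at most $c$. This is a contradiction.

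So some $r\in\mathcal R$ has $\varphi_r\le\lambda$ on all of $\Z_3$. Since $\zeta_+=k^{-1}(r_+-2sr_0+s^2r_-)$, the values $s=0,\pm1$ show that $|r_+|_3,|r_0|_3,|r_-|_3\le\lambda C/k$. Fix $b\ge0$ with $3^b\ge\lambda C$. Then $N3^br/k$ is an integer matrix, and its entries are within $N3^bC/k$ of those of $N3^bZ$. The numbers $N,b,C$ do not depend on $j$, so this contradicts the choice of $(\ell_j,Z_j)$ for large $j$. \qed

\subsection{Proof of Proposition~\ref{nc}}

Let $\chi_4$ be the nontrivial character modulo $4$, and let $\omega(s)$ be the number of distinct primes dividing $s$. For odd $p$, let $\rho(p)=1+(\frac np)$ be the number of square roots of $n$ modulo $p$. Put
\[
e_p=1+\frac{\chi_4(p)\rho(p)}p\ge\frac13,\qquad\fS=\prod_{2<p\le n}e_p,\qquad g_t(z)=\prod_{p\mid n-z^2,\ p\nmid2t}(1+\chi_4(p)).
\]
Since $\sum_p\chi_4(p)/p$ converges, Lemma~\ref{count} gives $|S_n^*|\gg\sqrt n\,\fS\gg\sqrt n/\log n$. The following sieve bound is proved in the Appendix.

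\begin{lemma}\label{sieve}
Let $n$ be large, and let $\mathcal Z$ be an arithmetic progression of $Y\ge n^{1/5}$ integers whose difference has all its prime factors dividing $t$. Then, with an absolute implied constant,
\[
\sum_{z\in\mathcal Z,\ z^2<n}g_t(z)\ll Y\prod_{p\le n,\ p\nmid2t}e_p .
\]
\end{lemma}

Classify the points $(x,y,z)\in S_n^*$ by $s=\gcd(x,y)$. Then $s$ is coprime to $n$ and $s^2\mid n-z^2$. By the formula for primitive representations as a sum of two squares, the number of points with given $s$ and $z$ is at most $4\cdot2^{\omega(s)}g_s(z)$. Put $s_0=\delta^{-1/2}$.

\emph{Points with $s>s_0$.} For a given $s$, the coordinate $z$ lies in at most $2^{\omega(s)+1}$ classes modulo $s^2$. If $s\le n^{1/8}$, Lemma~\ref{sieve} bounds the number of points by
\[
O(12^{\omega(s)}s^{-2}\sqrt n\,\fS)=O(s^{-3/2}\sqrt n\,\fS).
\]
If $n^{1/8}<s\le n^{1/3}$, we use the trivial bound $n^{o(1)}(\sqrt n/s^2+1)$. For $s>n^{1/3}$ there are $O(n^{1/3})$ possible pairs $(x',y')=(x/s,y/s)$ in all. For each of them, the equation $z^2+(x'^2+y'^2)s^2=n$ has $n^{o(1)}$ solutions $(z,s)$. Altogether there are $O(\delta^{1/4}\sqrt n\,\fS+n^{2/5})$ points with $s>s_0$.

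\emph{Points with $s\le s_0$.} Choose $R'$ so that $9^{\omega(r)}\le\delta r$ for all $r>R'$. By Dirichlet's theorem there is a reduced fraction $a/r$ with $r\le n^{1/4}$ and $|\alpha-a/r|\le1/(rn^{1/4})$. The hypothesis on $\alpha$ forces $r>R'$ once $n$ is large.

Put $Y=\lfloor\delta n^{1/4}\rfloor$, and cover $(-\sqrt n,\sqrt n)$ by $O(\sqrt n/(rY))$ blocks $J$ of $rY$ consecutive integers. On a block, $(\alpha-a/r)z$ varies by at most $\delta$. So for $z\in J$, the condition $\|\alpha z\|\le\delta$ confines $az$ modulo $r$ to a set $I$ of $\lfloor4\delta r\rfloor$ consecutive residues. Write $g_s=g_{rs}w$, where
\[
w(z)=\prod_{p\mid r,\ p\nmid2s}\big(1+\chi_4(p)\one_{p\mid n-z^2}\big)
\]
is nonnegative and has period $r$. Expanding the product, we obtain
\[
\sum_{z\bmod r,\ az\in I}w(z)=|I|\prod_{p\mid r,\ p\nmid2s}e_p+O(3^{\omega(r)})\ll\delta r\prod_{p\mid r,\ p\nmid2s}e_p .
\]
The last step uses $e_p\ge1/3$ and the choice of $R'$. Now apply Lemma~\ref{sieve}, with $t=rs$, to each of these residue classes within $J$, and sum over the blocks. This gives
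\[
\sum_{z^2<n,\ \|\alpha z\|\le\delta}g_s(z)\ll\delta\sqrt n\prod_{p\le n,\ p\nmid2s}e_p\le3^{\omega(s)}\delta\sqrt n\,\fS .
\]
Finally $\delta\sum_{s\le s_0}6^{\omega(s)}\ll\delta s_0^{3/2}=\delta^{1/4}$. Dividing both contributions by $|S_n^*|$ finishes the proof. \qed

\section{Spherical mean ergodic theorems}

Let $T:\Z^d\curvearrowright(X,\mu)$ be ergodic, and write $T^vf=f\circ T^v$. Let $T^M$ denote the action $v\mapsto T^{Mv}$, and let $E_M$ be the projection onto the $T^M$-invariant functions. We call $B$ \emph{$(M,\delta)$-equidistributed} if $\|E_M\one_B-\mu(B)\|_2\le\delta$. This is an $L^2$ version of the notion in \cite[\S3]{Bu}, from which we take the next lemma.

\begin{lemma}[Measure increment]\label{incr}
Let $\mu(B)>\epsilon$, $M\ge1$ and $\delta>0$. There are $q_0\le M^{\log(1/\epsilon)/\log(1+\delta^2)}$ and a $T^{q_0}$-ergodic component $\mu'\le q_0^d\mu$ of $\mu$ such that $\mu'(B)>\epsilon$ and $B$ is $(M,\delta)$-equidistributed for $(T^{q_0},\mu')$.
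\end{lemma}

\begin{proof}
The action $T^M$ has at most $M^d$ ergodic components, all of equal weight. If one of them gives $B$ measure greater than $(1+\delta^2)\mu(B)$, pass to it, replace $T$ by $T^M$, and repeat. There are at most $\log(1/\epsilon)/\log(1+\delta^2)$ steps. At the end, $f=E_M\one_B$ is bounded by $(1+\delta^2)\alpha$, where $\alpha=\int f$. Hence $\int(f-\alpha)^2\le\delta^2\alpha^2$.
\end{proof}

We write $A_nf=\sum_v\nu_n(v)T^vf$. For $d=3$, the measure $\nu_n$ is that of Theorem~\ref{exp3}. For $d\ge4$, it is the uniform probability measure on $S_n$.

\begin{thm}[Dimension three]\label{mean3}
Let $\eta,M,\nu_n$ be as in Theorem~\ref{exp3}. If $B$ is $(M,\delta)$-equidistributed, then $\limsup_n\|A_n\one_B-\mu(B)\|_2\le\delta+\eta$.
\end{thm}

\begin{proof}
We have $\|A_n(E_M\one_B-\mu(B))\|_2\le\delta$. The spectral measure of $\one_B-E_M\one_B$ has total mass at most $1$ and vanishes on $M^{-1}\Z^3/\Z^3$. Apply Theorem~\ref{exp3} and Fatou's lemma to it.
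\end{proof}

For the rest of this section let $d\ge4$ and $n\in\cA_d$. The measures $p^i\one_{|x|^2\equiv n\,(p^i)}\,dx$ on $\Z_p^d$ converge, as $i\to\infty$, to a measure with Fourier transform $\sum_{j\ge0}K_n(p^j,\xi)$. Its mass is bounded below independently of $p$ and $n$. For odd $p$, the Gauss sum bound gives mass at least $1-1/p$. For $p=2$, the congruence $|x|^2\equiv n\pmod8$ has a solution with an odd coordinate, and Hensel's lemma gives mass at least $8^{1-d}$.

Let $\sigma_{n,p}$ be this measure, normalised to mass $1$. Let $P_n$ be convolution with $\bigotimes_p\sigma_{n,p}$ on $\widehat\Z^d=\prod_p\Z_p^d$, and let $L_n(\xi)$, for $\xi\in\Q^d/\Z^d$, be its multiplier. By the Chinese remainder theorem,
\begin{equation}\label{euler}
\sum_kK_n(k,\xi)=L_n(\xi)\sum_kK_n(k,0).
\end{equation}

Let $\cK$ be the $\sigma$-algebra generated by the eigenfunctions of $T$ with rational eigenvalue. By the Halmos--von Neumann theorem, this factor is the rotation on a quotient group of $\widehat\Z^d$. We may therefore regard $\cK$-measurable functions as the functions on $\widehat\Z^d$ invariant under a certain closed subgroup. On them, $E_M$ is the average over cosets of $M\widehat\Z^d$.

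\begin{thm}[Dimension at least four]\label{mean4}
For each $f\in L^2(X,\mu)$ we have $\|A_nf-P_n\mathbb E(f|\cK)\|_2\to0$.
\end{thm}

We first prove a maximal inequality for $\cM f=\sup_{n\in\cA_d}|P_nf|$. Its local part is the Gauss sum argument of Magyar, Stein and Wainger \cite{MSW}. Summing their estimates over all moduli diverges when $d=4$, so we combine the primes one at a time instead.

\begin{lemma}\label{max}
On $L^2(\widehat\Z^d)$ we have $\|\cM f\|_2\le C_1\|f\|_2$, with $C_1=C_1(d)$. For each $\eta>0$ there is $M$ such that $\|\cM(f-E_Mf)\|_2\le\eta\|f\|_2$ for all $f$.
\end{lemma}

\begin{proof}
We may assume that $f$ is a trigonometric polynomial. Let $\cM_pf=\sup_n|\sigma_{n,p}*f|$, acting in the $p$-adic variable.

Suppose that all frequencies of a function $f$ on $\Z_p^d$ have order at least $p^j$, where $j\ge1$. Let $\mathcal G_b$ be the operator with multiplier $\mathcal G(b,\cdot)$. Then $\cM_pf\ll\sum_b|\mathcal G_bf|$, where $b$ runs over the elements of order $p^i$ with $i\ge j$. Hence
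\begin{equation}\label{local}
\|\cM_pf\|_2\ll\sum_{i\ge j}p^ip^{-2i}\|f\|_2\ll p^{-j}\|f\|_2 .
\end{equation}
For a general $f$ on $\Z_p^d$ with mean $\bar f$, the Cauchy--Schwarz inequality now gives
\[
\|\cM_pf\|_2\le|\bar f|+Cp^{-1}\|f-\bar f\|_2\le(1+C^2p^{-2})^{1/2}\|f\|_2 .
\]
The measures are positive, so $\cM f$ is dominated by the composition, in any order, of the $\cM_p$ over the finitely many primes on which $f$ depends. The first claim follows with $C_1=\prod_p(1+C^2p^{-2})^{1/2}$.

Now let $p^{j_p}$ be the least power of $p$ not dividing $M$. Decompose $f-E_Mf=\sum_pf_p$ orthogonally. Here $f_p$ collects the frequencies $\xi$ for which $p$ is the least prime such that the $p$-part of $M\xi$ is nonzero. Applying $\cM_p$ first and using \eqref{local}, we get $\|\cM f_p\|_2\ll p^{-j_p}\|f_p\|_2$. Therefore
\[
\|\cM(f-E_Mf)\|_2\ll\Big(\sum_pp^{-2j_p}\Big)^{1/2}\|f\|_2 .
\]
The sum tends to $0$ as $M$ runs through the factorials.
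\end{proof}

\begin{proof}[Proof of Theorem~\ref{mean4}]
By the spectral theorem and dominated convergence, it is enough to show that $\widehat{\nu_n}(\theta)-L_n(\theta)\to0$ for rational $\theta$, and that $\widehat{\nu_n}(\theta)\to0$ for all other $\theta$.

By \eqref{tail}, the terms of Theorem~\ref{kloos} with $k>n^{1/10}$ contribute $o(1)$. The remaining points $\xi$ are $n^{-1/5}$-separated, so at most one of them, say $\theta_n$, has $|\theta-\theta_n|<\frac12n^{-1/5}$. The others contribute $o(1)$, by \eqref{tail} and the bound $|\widetilde\sigma(y)|\ll|y|^{-3/2}$. At $\theta_n$ the factor $\psi$ equals $1$, and we complete the sum over $k$ using \eqref{tail} and \eqref{euler}.

Divide by the same formula at $\theta=0$, using the classical bound $|S_n|\gg n^{d/2-1}$ for $n\in\cA_d$. We obtain
\[
\widehat{\nu_n}(\theta)=L_n(\theta_n)\,\widetilde\sigma(\sqrt n(\theta-\theta_n))+o(1),
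\]
where the main term is absent if $\theta_n$ does not exist. If $\theta$ is rational, then $\theta_n=\theta$ for large $n$. Otherwise the order of $\theta_n$ tends to infinity, and Lemma~\ref{max}, applied to characters, shows that $L_n(\theta_n)\to0$.
\end{proof}

\section{Locally isometric embeddings of trees}

One counting lemma serves in all dimensions.

\begin{lemma}\label{tree}
Let $H\subset X$ and $0<c\le1$. Suppose that $\limsup_n\int_H(c-A_n\one_H)_+\,d\mu\le\gamma$, where $m\gamma<c^{m-1}\mu(H)$. Then there is $N_0$ with the following property. Given a tree with $m$ vertices and numbers $n_e\in\cA_d$, $n_e>N_0$, on its edges, there is an injection $\iota:V\to\Z^d$ such that $\mu(\bigcap_vT^{-\iota(v)}H)>0$ and the displacement along each edge $e$, directed away from a root, lies in the support of $\nu_{n_e}$.
\end{lemma}

\begin{proof}
Send the root to $0$, and choose the displacements independently with laws $\nu_{n_e}$. For a tree $\tau$, let $I(\tau)$ be the expectation of $\mu(\bigcap_vT^{-\iota(v)}H)$. Let $\tau'$ be obtained by removing a leaf other than the root, together with its edge $e$. Average first over the position of that leaf, and use
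\[
\one_HA_{n_e}\one_H\ge c\one_H-\one_H(c-A_{n_e}\one_H)_+ .
\]
This gives $I(\tau)\ge cI(\tau')-\gamma-o(1)$ as $N_0\to\infty$. By induction, $I(\tau)\ge c^{m-1}\mu(H)-m\gamma-o(1)$. The probability that $\iota$ is not injective is at most $m^2\max_{e,v}\nu_{n_e}(v)=o(1)$. So the injective maps make a positive contribution when $N_0$ is large.
\end{proof}

To make $q$ independent of $m$ we need $\gamma=0$. We achieve this by repeatedly deleting points with too few neighbours, as one does to find a subgraph of large minimum degree. Below, $|\cdot|$ denotes Haar measure on $\widehat\Z^d$.

\begin{lemma}\label{core}
Let $d\ge4$ and $0<\epsilon<1$. There are $M$ and $\delta>0$ with the following property. Let $f:\widehat\Z^d\to[0,1]$ have mean $\alpha>\epsilon$ and satisfy $\|E_Mf-\alpha\|_2\le\delta$. Then there is a set $\Omega$, invariant under all translations that fix $f$, such that $\int_\Omega f\ge\epsilon/2$ and
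\[
P_n(f\one_\Omega)\ge\epsilon/2\quad\text{almost everywhere on }\Omega,\text{ for every }n\in\cA_d .
\]
\end{lemma}

\begin{proof}
Take $M_1$ from Lemma~\ref{max} with $\eta=\epsilon/16$, and put $t=\epsilon/(8M_1^d)$. If $|D|\le t$, then $E_{M_1}\one_D\le\epsilon/8$ everywhere. Chebyshev's inequality then gives
\begin{equation}\label{contract}
|\{\cM\one_D>\epsilon/4\}|\le|\{\cM(\one_D-E_{M_1}\one_D)>\epsilon/8\}|\le|D|/4 .
\end{equation}
Next, $\|\cM(f-\alpha)\|_2\le\|\cM(f-E_Mf)\|_2+C_1\delta$. By Lemma~\ref{max} we can thus choose $M$ and $\delta$, depending only on $\epsilon$ and $d$, so that $D_0=\{\cM(f-\alpha)>\epsilon/4\}$ has measure at most $t/2$.

Define $D_{i+1}=D_0\cup\{\cM\one_{D_i}>\epsilon/4\}$. These sets increase, and $|D_i|\le t$ for all $i$ by \eqref{contract} and induction. Their union $D$ has measure at most $t$, and by monotone convergence it contains $\{\cM\one_D>\epsilon/4\}$. Let $\Omega$ be the complement of $D$. Then $\int_\Omega f\ge\alpha-t\ge\epsilon/2$. On $\Omega$ we have $P_n(f\one_\Omega)\ge P_nf-P_n\one_D\ge\alpha-\epsilon/2\ge\epsilon/2$. The whole construction commutes with translations.
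\end{proof}

\begin{proof}[Proof of Theorem~\ref{rec}]
First let $d=3$. Put $\eta=\delta=\epsilon^m/(2m)$, and take $k,M,\nu_n$ from Theorem~\ref{exp3}. Take $q_0$ and $\mu'$ from Lemma~\ref{incr}, and work in the system $(T^{q_0},\mu')$. By Theorem~\ref{mean3}, Lemma~\ref{tree} applies with $H=B$, $c=\epsilon$ and $\gamma=\epsilon^m/m$. If $\iota$ is the resulting injection, then $q_0\iota$ has squared edge lengths $(q_0k)^2n_e$. Since $\mu'\le q_0^3\mu$, the theorem holds with $q=q_0k$.

Now let $d\ge4$. Take $M,\delta$ from Lemma~\ref{core}, and again pass to $(T^{q_0},\mu')$ using Lemma~\ref{incr}. Apply Lemma~\ref{core} to $f=\mathbb E(\one_B|\cK)$. The set $\Omega$ is $\cK$-measurable, so $H=B\cap\Omega$ has $\mathbb E(\one_H|\cK)=f\one_\Omega$ and $\mu'(H)\ge\epsilon/2$. By Theorem~\ref{mean4}, Lemma~\ref{tree} applies with $c=\epsilon/2$ and $\gamma=0$, for every $m$. The theorem holds with $q=q_0$.
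\end{proof}

\section{Optimality}

\begin{proof}[Proof of Theorem~\ref{sharp}]
(i) The sum of $1/p$ over the primes $p\equiv3\pmod4$ diverges. So there are disjoint finite sets $\mathcal P_1,\mathcal P_2,\dots$ of such primes with
\[
\prod_{p\in\mathcal P_j}\Big(1-\frac{p-1}{p^2}\Big)<2^{-j}\delta .
\]
Let $F$ be the set of $w\in\widehat\Z$ such that every $\mathcal P_j$ contains a prime dividing $w$ exactly once. Its measure exceeds $1-\delta$. By the pointwise ergodic theorem for $w\mapsto w+1$, there is $w_0\in\widehat\Z$ such that
\[
B=\{y\in\Z^3:y_3+w_0\in F\}
\]
has density greater than $1-\delta$.

Given a progression, choose $j$ so that no prime of $\mathcal P_j$ divides its difference, and put $m=\prod_{p\in\mathcal P_j}p^2$. Any $m$ consecutive terms cover all the residues modulo $m$. Suppose that the star with these labels is embedded in $B$ with centre $x$, and put $w=x_3+w_0$. One of the labels $t$ satisfies, for every $p\in\mathcal P_j$,
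\[
t\equiv w^2\pmod{p^2}\ \text{ if }p\nmid w,\qquad t\equiv p\pmod{p^2}\ \text{ if }p\mid w .
\]
Let $y\in B$ be the corresponding leaf, and let $p\in\mathcal P_j$ divide $w'=y_3+w_0$ exactly once. Then
\[
(y_1-x_1)^2+(y_2-x_2)^2=t-(w'-w)^2
\]
is congruent modulo $p^2$ to $2ww'$ in the first case, and to $p$ in the second. Either way $p$ divides it exactly once. For a sum of two squares this is impossible, since $p\equiv3\pmod4$.

(ii) For $d\le4$, a vector with $8\mid|v|^2$ has only even coordinates. So if $a\ge1$ and $|v|^2=4^aq^2$, then $v=2^{a-1}u$ with $|u|=2q$, and $q\le\max_i|u_i|\le2q$. Choose $\alpha$ such that the sequence $2^a\alpha$ is dense modulo $1$, and let
\[
B=\{x:\|\alpha x_i\|<1/10\text{ for all }i\}.
\]
For infinitely many $a$, the number $2^{a-1}\alpha$ lies in $(\frac1{5q},\frac1{4q})$ modulo $1$. For these $a$, every $v$ as above has $\|\alpha v_i\|>1/5$ for some $i$, so $v\notin B-B$.

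(iii) Let $2^a$ be the largest power of $2$ dividing $q$, and put $b=\max(a-1,0)$. Let $B$ be the set of $x$ such that $4\mid\lfloor x_i/2^b\rfloor$ for all $i$. If $|v|^2=q^2n$, then $v\in2^b\Z^d$, as in (ii). If also $v\in B-B$, then $v\in2^{b+2}\Z^d$. This gives $4^{a+1}\mid q^2n$, so $n$ is even.
\end{proof}

\appendix
\section{The sieve bound}

We prove Lemma~\ref{sieve} by the method of Erd\H os and Shiu \cite{Sh}. Let $\mathcal P$ be the set of primes $p\le n$ not dividing $2t$. Put $D=n^{1/100}$ and $y_i=D^{1/i}$.

Given $z$ with $z^2<n$, list in increasing order the primes of $\mathcal P$ that divide $n-z^2$. Let $a$ be the product of the longest initial segment whose product is at most $D$. Let $P$ be the next prime on the list, with $P=\infty$ if there is none. We say that $z$ has type $1$ if $P>y_2$, and type $i\ge2$ if $y_{i+1}<P\le y_i$.

If $z$ has type $i$, then the listed primes not dividing $a$ all exceed $y_{i+1}$. There are at most $100(i+1)$ of them, so
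\[
g_t(z)\le2^{100(i+1)}\prod_{p\mid a}(1+\chi_4(p)).
\]
If $i\ge2$, then also $a>D/P\ge D^{1/2}$, and every prime factor of $a$ is at most $y_i$.

The condition $a\mid n-z^2$ selects $\rho(a)=\prod_{p\mid a}\rho(p)$ subprogressions of $\mathcal Z$, each with $Y/a+O(1)$ terms. Apply Brun's upper bound sieve \cite[Theorem 2.2]{HR} to each of them, removing $\rho(p)\le2$ classes for every $p\in\mathcal P$ with $p\le y_{i+1}$ and $p\nmid a$. Together with Mertens' theorem, this shows that the number of $z$ of type $i$ with a given $a$ is
\[
\ll i^2\,Y\,\Pi\prod_{p\mid a}\frac{\rho(p)}{p-\rho(p)},\qquad\text{where }\ \Pi=\prod_{p\in\mathcal P}\Big(1-\frac{\rho(p)}p\Big).
\]
Put $h(p)=(1+\chi_4(p))\rho(p)/(p-\rho(p))\ll1/p$, and extend $h$ multiplicatively to squarefree products of primes in $\mathcal P$. Then type $i$ contributes $O(i^22^{100i}Y\,\Pi\sum_ah(a))$, where $a$ runs over the values possible for that type.

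For $i=1$ we use $\sum_ah(a)\le\prod_{p\in\mathcal P}(1+h(p))$. For $i\ge2$, put $\sigma=200i/\log D$. For $p\le y_i$ we have $p^\sigma-1\ll\sigma\log p$, and $\sigma\sum_{p\le y_i}(\log p)/p\ll1$. Rankin's trick therefore gives
\[
\sum_ah(a)\le D^{-\sigma/2}\prod_{p\in\mathcal P,\ p\le y_i}(1+h(p)p^\sigma)\ll e^{-100i}\prod_{p\in\mathcal P}(1+h(p)).
\]
The series $\sum_ii^2(2/e)^{100i}$ converges, and $(1-\rho(p)/p)(1+h(p))=e_p$. The lemma follows. \qed

\end{document}
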